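\documentclass{amsart}
\usepackage{amssymb,amsmath,tikz-cd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\Db}{\mathcal{D}^b_{\mathrm{coh}}}
\newcommand{\Dperf}{\mathcal{D}_{\mathrm{perf}}}
\newcommand{\cEnd}{\mathcal{E}nd}
\newcommand{\cHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

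\title{Tilting bundles across small flips and flops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a normal Gorenstein variety with a resolution that is small in the sense of Goresky and MacPherson. We prove that if $Y$ has a noncommutative crepant resolution given by divisorial sheaves, then every crepant resolution of $Y$, projective or not, is derived equivalent to it. We also show that the perfect derived category shrinks under Gorenstein flips and flops whose flipped fibres are linear spaces of constant dimension, provided that the fibre product is small. Both results hold in every dimension, and neither assumes anything about the graded ring that controls the flip/flop.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since the work of Bondal and Orlov \cite{BO95, BO02} and of Kawamata \cite{Kaw02}, the steps of the minimal model program have been expected to be visible in the derived category. For the steps that contract no divisor, the expectation is this:
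\begin{equation}\label{principle}
\parbox{0.85\textwidth}{A flop should induce an equivalence of derived categories, and a flip should embed the derived category of the flipped variety into that of the original one.}
\end{equation}
Van den Bergh \cite{VdB04b} proposed to include noncommutative crepant resolutions in the first half of \eqref{principle}. The strongest forms of these expectations have recently been disproved, for arbitrary $K$-inequalities in \cite{ZZ26} and for strongly crepant categorical resolutions in \cite{HS26}.

Most of the positive results use one of three kinds of input. The first is low dimension, either of the fibres \cite{Bri02, VdB04a} or of the variety \cite{IW13}. The second is a symplectic form \cite{Kal08}. The third is a presentation of the birational map as a variation of GIT quotients of a space that is smooth, or whose equations are under control \cite{HL15, BFK19, HLS20, CF20}.

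Every flip or flop has a presentation as a variation of GIT quotients, given by a sheaf $\cA$ of $\bZ$-graded rings, but one knows very little about the singularities of $\cA$. Yeung \cite{Yeu19} found a property that holds regardless of them: the two local cohomology complexes of $\cA$ are dual to each other. His approach to \eqref{principle} through this duality meets a convergence problem when $\cA$ is singular \cite{Yeu20}. In this paper we combine duality with a bound on the dimension of the fibres \emph{relative to the codimension of their images}. This gives cases of \eqref{principle} in which nothing about $\cA$ has to be known.

Let $\pi : X \to Y$ be a proper birational morphism of normal varieties. For a point $y \in Y$, not necessarily closed, we write
\[
c(y) := \dim \cO_{Y,y} \qquad \text{and} \qquad d_X(y) := \dim X_y .
\]

\begin{defn}
The morphism $\pi$ is \emph{IH-small} if $2d_X(y) < c(y)$ whenever $d_X(y) > 0$.
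\end{defn}

This is smallness in the sense of \cite{GM83}. It implies that $\pi$ contracts no divisor. It allows fibres of any dimension, and the dimension may jump any number of times.

\begin{defn}
Let $Y$ be a normal Gorenstein variety and $M \neq 0$ a reflexive sheaf on $Y$. The sheaf of algebras $\Lambda = \cEnd(M)$ is a \emph{noncommutative crepant resolution} (NCCR) if it is maximal Cohen-Macaulay over $\cO_Y$, and if every coherent $\Lambda$-module has finite projective dimension locally on $Y$. It is \emph{splitting} if $M = \bigoplus_i \cO_Y(D_i)$ for some Weil divisors $D_i$.
\end{defn}

Our first main result is the following.

\begin{thm}\label{main1}
Let $Y$ be a normal Gorenstein variety that has an IH-small resolution, and let $\Lambda = \cEnd(\bigoplus_i \cO_Y(D_i))$ be a splitting NCCR. Then on every crepant resolution $X \to Y$, projective or not, the line bundles of the strict transforms of the $D_i$ form a tilting bundle over $Y$, which induces an equivalence
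\[
\Db(X) \simeq \Db(Y,\Lambda).
\]
In particular, all crepant resolutions and all splitting NCCRs of $Y$ are derived equivalent.
\end{thm}

Thus a hypothesis on a single resolution takes care of all the others. The two resolutions are compared directly, so we never meet the possibly singular varieties that occur in a chain of flops between them.

\begin{cor}\label{cor1}
Let $Y$ be a normal Gorenstein variety. Suppose that some IH-small resolution of $Y$ has a tilting bundle over $Y$ that is a direct sum of line bundles. Then any two crepant resolutions of $Y$ are derived equivalent over $Y$.
\end{cor}

Our second main result includes flips and allows singular varieties. We work in the following setting, which is essentially that of \cite{Yeu19}. We are given small projective birational morphisms of normal varieties
\begin{equation}\label{logflip}
\begin{tikzcd}[row sep = 0]
X^- \ar[rd, "\pi^-"] & & X^+ \ar[ld, "\pi^+"'] \\
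& Y
\end{tikzcd}
\end{equation}
and Cartier divisors $D^{\pm}$ on $X^{\pm}$ with the same strict transform $D_Y$ on $Y$, such that
\begin{equation}\label{setting}
\parbox{0.85\textwidth}{(i) $-D^-$ is $\pi^-$-ample and $D^+$ is $\pi^+$-ample;\\
(ii) $X^{\pm}$ have rational Gorenstein singularities;\\
(iii) $K_{X^{\pm}} \sim aD^{\pm}$ locally over $Y$, for an integer $a \geq 0$.}
\end{equation}
This is a flop if $a = 0$ and a flip if $a > 0$. We say that $\pi^+$ has \emph{linear fibres of dimension $d$} if $D^+$ is $\pi^+$-free, and every scheme-theoretic geometric fibre of positive dimension, polarized by $D^+$, is isomorphic to $(\bP^d, \cO(1))$. The same term applies to $\pi^-$, with $-D^-$ in place of $D^+$. Let $n = \dim Y$, and let $E \subset X^- \times_Y X^+$ be the preimage of the locus over which $\pi^{\pm}$ are not isomorphisms.

\begin{thm}\label{main2}
In the setting \eqref{setting}, suppose that $\pi^+$ has linear fibres of dimension $d$.
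\begin{enumerate}
\item If $\dim E < n$, then there is a fully faithful functor $\Dperf(X^+) \to \Dperf(X^-)$.
\item If $a = 0$, if $\pi^-$ also has linear fibres of dimension $d$, and if $\dim E \leq n$, then there are equivalences $\Dperf(X^+) \simeq \Dperf(X^-)$ and $\Db(X^+) \simeq \Db(X^-)$.
\end{enumerate}
\end{thm}

Part (1) contains the standard flips of \cite{BO95}, and part (2) contains the Mukai flops of \cite{Kaw02, Nam03}. In part (1) only the dimension of the fibres of $\pi^-$ is restricted, and the ring $\cA = \bigoplus_{i \in \bZ} \cO_Y(iD_Y)$ may be very far from a complete intersection (Example \ref{cones}). The closest earlier results that we know for singular $\cA$ are those of \cite{HL15, CF20, Yeu20}, where conditions are imposed on $\cA$ or on a resolution of it.

We stress that these theorems fall short of \eqref{principle}, which we neither prove nor disprove. They cover situations in which one side has a tilting bundle made of line bundles. Moreover, the vanishing theorem behind Theorem \ref{main1} already fails when $2d_X(y) = c(y)$ is allowed, as we show in Section \ref{example_sec}.

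Let us describe the proofs. In both cases the task is to show that certain line bundles have no higher direct images, although they are not nef and so lie outside the range of the Kawamata-Viehweg theorem. We localize at a generic point $y$ of the support of these direct images, where they have finite length. The dimension of the fibre bounds their degrees from above, and duality bounds them from below. For an IH-small morphism the two bounds are incompatible (Proposition \ref{small_vanishing}). For a flip/flop with $\dim E \leq n$ they leave only the top cohomology of a fibre, which can be computed on the fibre itself (Theorem \ref{purity}). Such degree counts are familiar from intersection cohomology \cite{GM83} and from perverse coherent sheaves \cite{AB10}, and depth arguments are used in a similar spirit in \cite{IW13}. The passage from a fully faithful functor to an equivalence follows \cite{BKR01}.

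\medskip
\textbf{Conventions.} Varieties are integral, separated and of finite type over $\bC$. A resolution is a proper birational morphism from a smooth variety. A vector bundle $T$ on $X$ is \emph{tilting over $Y$} if $R^q\pi_*\cEnd(T) = 0$ for $q > 0$, and if $T$ generates the unbounded derived category of quasi-coherent sheaves on the preimage of each affine open subset of $Y$. Modules are right modules.

\section{Local cohomology along the fibres}

In this section, $\pi : X \to Y$ is a proper birational morphism of normal varieties, and $X$ is Gorenstein. We shift the dualizing complex $\omega_Y^{\bullet}$ so that it sits in degree $0$ on the smooth locus. Then $\pi^!\omega_Y^{\bullet} \cong \omega_X$. Put $\bD := \bR\cHom(-,\omega_Y^{\bullet})$.

We use two forms of duality \cite{Har66}. Grothendieck duality gives, for a vector bundle $F$ on $X$,
\begin{equation}\label{GD}
\bD(\bR\pi_*F) \cong \bR\pi_*(F^{\vee} \otimes \omega_X).
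\end{equation}
Local duality gives, for $C \in \Db(Y)$ and $y \in Y$,
\begin{equation}\label{LD}
H^q_y(C) \cong \bigl(\cH^{c(y)-q}(\bD C)_y\bigr)^*,
\end{equation}
where $H^q_y$ is the local cohomology of the stalk at $y$, and $(-)^*$ is the Matlis dual over $\cO_{Y,y}$. In particular, a coherent sheaf $N$ is maximal Cohen-Macaulay if and only if $\bD N$ is concentrated in degree $0$.

\begin{lem}\label{bounds}
Let $F$ be a vector bundle on $X$, and let $y \in Y$, $c = c(y)$ and $d = d_X(y)$.
\begin{enumerate}
\item We have $(R^q\pi_*F)_y = 0$ for $q > d$, and $H^q_y(\bR\pi_*F) = 0$ for $q < c-d$.
\item We have $(R^d\pi_*F)_y = 0$ if and only if $H^d(X_y, F|_{X_y}) = 0$.
\item If neither $F$ nor $F^{\vee} \otimes \omega_X$ has higher direct images, then $\pi_*F$ is maximal Cohen-Macaulay.
\end{enumerate}
\end{lem}

\begin{proof}
The first statement of (1) holds for every coherent sheaf, by the theorem on formal functions. The second follows from the first, applied to $F^{\vee} \otimes \omega_X$, together with \eqref{GD} and \eqref{LD}. It also follows that the functor $(R^d\pi_*(-))_y$ is right exact. Applying it to the tensor product of $F$ with a presentation of the residue field $k(y)$, we get $(R^d\pi_*F)_y \otimes k(y) \cong H^d(X_y,F|_{X_y})$, so (2) is Nakayama's lemma. Part (3) follows from \eqref{GD}.
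\end{proof}

For IH-small morphisms, the last part has a converse.

\begin{prop}\label{small_vanishing}
Suppose that $\pi$ is IH-small, and let $F$ be a vector bundle on $X$ such that $\pi_*F$ is maximal Cohen-Macaulay. Then $R^q\pi_*F = 0$ for all $q > 0$.
\end{prop}

\begin{proof}
Consider the exact triangle
\[
\pi_*F \longrightarrow \bR\pi_*F \longrightarrow C \longrightarrow \pi_*F[1], \qquad C := \tau_{\geq 1}\bR\pi_*F .
\]
Suppose that $C \neq 0$, and let $y$ be a generic point of its support. Put $c = c(y)$ and $d = d_X(y)$. The cohomology of $C_y$ has finite length, so that $H^q_y(C) = (R^q\pi_*F)_y$ for $q \geq 1$. Choose $q$ for which this is nonzero. Then $1 \leq q \leq d$, and hence $c \geq 2d+1$. We have an exact sequence
\[
H^q_y(\bR\pi_*F) \longrightarrow H^q_y(C) \longrightarrow H^{q+1}_y(\pi_*F).
\]
The first term is zero by Lemma \ref{bounds}(1), because $q \leq d < c-d$. The last term is zero because $q+1 \leq d+1 < c$ and $\pi_*F$ is maximal Cohen-Macaulay. This is a contradiction.
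\end{proof}

Next we check that IH-smallness does not depend on the choice of a crepant resolution.

\begin{lem}\label{same_dim}
If $X$ and $X'$ are crepant resolutions of a normal Gorenstein variety $Y$, then $d_X(y) = d_{X'}(y)$ for all $y \in Y$.
\end{lem}

\begin{proof}
We may assume that $y$ is not the generic point. Let $\xi'$ be the generic point of a component of $X'_y$ of maximal dimension. It has codimension $c(y) - d_{X'}(y)$ in $X'$. The order of vanishing at $\xi'$ is a divisorial valuation whose log discrepancy on the smooth variety $X'$ equals this codimension. By crepancy it has the same log discrepancy on $X$. Its centre on $X$ lies over $y$, so the centre has codimension at least $c(y) - d_X(y)$. On a smooth variety, the log discrepancy of a divisorial valuation is at least the codimension of its centre. Hence $d_{X'}(y) \leq d_X(y)$, and we conclude by symmetry.
\end{proof}

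\section{Small resolutions and noncommutative resolutions}

We begin by recalling some standard tilting theory (see, e.g., \cite{VdB04a}). Let $\pi : X \to Y$ be proper, let $T$ be a vector bundle on $X$ such that $\cEnd(T)$ has no higher direct images, and put $\Lambda := \pi_*\cEnd(T)$. There is a pair of adjoint functors
\begin{equation}\label{adjoint}
G := \pi^{-1}(-) \otimes^{\mathbf{L}}_{\pi^{-1}\Lambda} T, \qquad H := \bR\pi_*\cHom(T,-)
\end{equation}
between the derived categories of quasi-coherent $\Lambda$-modules and of quasi-coherent sheaves on $X$. Their unit and counit may be tested locally on $Y$. The unit is an isomorphism, so that $G$ restricts to a fully faithful functor $\Dperf(Y,\Lambda) \to \Dperf(X)$.

If $T$ is tilting over $Y$, then $G$ and $H$ are inverse equivalences. They preserve perfect complexes, which are locally the compact objects. They also preserve $\Db$. This is clear for $H$. For $N \in \Db(Y,\Lambda)$, the complex $GN$ is bounded above with coherent cohomology. Since $H$ has finite cohomological dimension, it sends the map $\tau_{\leq -m}GN \to GN$ to zero for $m \gg 0$. So this map is zero, and $GN$ is bounded.

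If $\pi$ is birational and contracts no divisor, then each reflexive sheaf $M$ on $Y$ has a \emph{strict transform} $M_X$. This is the reflexive sheaf on $X$ that agrees with $M$ where $\pi$ is an isomorphism. The following result is the general form of Theorem \ref{main1}. Notice that smoothness of $X$ is part of the conclusion.

\begin{thm}\label{general}
Let $\pi : X \to Y$ be an IH-small morphism of normal Gorenstein varieties, and let $\Lambda = \cEnd(M)$ be an NCCR of $Y$. If $T := M_X$ is locally free, then $X$ is smooth, $T$ is tilting over $Y$, and \eqref{adjoint} gives an equivalence $\Db(X) \simeq \Db(Y,\Lambda)$.
\end{thm}

\begin{proof}
Since $\pi$ contracts no divisor, we have $\pi_*\cEnd(T) = \Lambda$ and $\omega_X \cong \pi^*\omega_Y$. The latter says that $\pi^!\cO_Y \cong \cO_X$. As $\Lambda$ is maximal Cohen-Macaulay, Proposition \ref{small_vanishing} shows that $\cEnd(T)$ has no higher direct images.

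The remaining claims are local, so assume that $Y = \Spec R$. We have $\Db(Y,\Lambda) = \Dperf(Y,\Lambda)$. Thus $G : \Db(Y,\Lambda) \to \Db(X)$ is fully faithful, with right adjoint $H$, and its image $\mathcal{B}$ is the thick subcategory generated by $T$. Let $\mathcal{C} \subset \Db(X)$ be the kernel of $H$, so that $\Db(X) = \langle \mathcal{C}, \mathcal{B} \rangle$. For $C \in \mathcal{C}$, Grothendieck duality gives
\[
\bR\Hom_X(C,T) \cong \bR\Hom_X(T^{\vee} \otimes C, \pi^!\cO_Y) \cong \bR\Hom_R(HC, R) = 0 .
\]
Hence the decomposition is completely orthogonal, and every indecomposable object of $\Db(X)$ lies in $\mathcal{B}$ or in $\mathcal{C}$.

The sheaf $\cO_X$ and the skyscraper sheaves $\cO_x$ of closed points are indecomposable, and $\Hom(\cO_X,\cO_x) \neq 0$. So they all lie in the same summand. The other summand is orthogonal to all skyscraper sheaves, and is therefore zero. Since $T \neq 0$, we get $\mathcal{B} = \Db(X)$. Thus $T$ is a generator, and every coherent sheaf on $X$ is a perfect complex, which means that $X$ is smooth.
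\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
An IH-small resolution of $Y$ contracts no divisor, so it is crepant. By Lemma \ref{same_dim}, every crepant resolution $X$ of $Y$ is IH-small. The strict transform of $\bigoplus_i \cO_Y(D_i)$ is a sum of reflexive sheaves of rank one on a smooth variety, so it is locally free. Now apply Theorem \ref{general}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $T$ be the given tilting bundle on $\pi : X \to Y$. Then $M := \pi_*T$ is a sum of divisorial sheaves, and $\Lambda := \pi_*\cEnd(T) = \cEnd(M)$. The sheaf $\Lambda$ is maximal Cohen-Macaulay by Lemma \ref{bounds}(3), since $\cEnd(T)$ is self-dual and $\omega_X$ is trivial locally over $Y$. Since $X$ is smooth, the equivalence \eqref{adjoint} shows that $\Db(Y,\Lambda) = \Dperf(Y,\Lambda)$. So $\Lambda$ is a splitting NCCR, and Theorem \ref{main1} applies.
\end{proof}

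\begin{rem}
For fixed $M$, the equivalences $\Phi_{X,X'} := G_{X'} \circ H_X$ are the identity over the smooth locus of $Y$, and satisfy $\Phi_{X',X''} \circ \Phi_{X,X'} \cong \Phi_{X,X''}$.

The splitting hypothesis served only to make $M_X$ locally free. So Theorem \ref{main1} holds, with the same proof, whenever $M$ is obtained from divisorial sheaves and the sheaf $(\Omega_Y^1)^{\vee\vee}$ by taking direct sums, direct summands, duals and reflexive tensor products.
\end{rem}

\section{Flips and flops}

We now work in the setting \eqref{setting}. We write $L$ for either of the line bundles $\cO(D^{\pm})$, and $d^{\pm}(y)$ for $d_{X^{\pm}}(y)$. Since $\pi^{\pm}$ are small, we have $\pi^{\pm}_*L^i = \cA_i := \cO_Y(iD_Y)$ for all $i$. Each of $\pi^{\pm}$ is an isomorphism exactly over the open set where $D_Y$ is Cartier. Therefore $d^-(y) > 0$ if and only if $d^+(y) > 0$, and we call such a point \emph{exceptional}. We have
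\[
\dim E = \max\{\, n - c(y) + d^-(y) + d^+(y) \; : \; y \text{ exceptional} \,\}.
\]

The statements of this section are local on $Y$, so we assume that $\omega_{X^{\pm}} \cong L^a$. The varieties $X^{\pm}$ have canonical singularities, and the relative Kawamata-Viehweg vanishing theorem \cite[Theorem 1-2-5]{KMM87} gives
\begin{equation}\label{KV}
\bR\pi^+_*L^i = \cA_i \quad \text{for } i \geq a, \qquad\qquad \bR\pi^-_*L^i = \cA_i \quad \text{for } i \leq a .
\end{equation}
Our aim is to extend these two ranges. For $k \geq 0$, put
\[
C^+_k := \tau_{\geq 1}\bR\pi^+_*L^{-k} \qquad \text{and} \qquad C^-_k := \tau_{\geq 1}\bR\pi^-_*L^{a+k} .
\]
Up to a shift, these are weight components of the two local cohomology complexes of $\cA$. The next lemma is Yeung's duality \cite{Yeu19}, read in a single weight. As we do not need its compatibility with the $\cA$-module structures, we can include a short proof.

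\begin{lem}[Yeung]\label{yeung}
For each $k \geq 0$, there is an isomorphism $C^-_k \cong \bD(C^+_k)[1]$.
\end{lem}

\begin{proof}
By \eqref{KV}, the truncation triangle that defines $C^+_k$ can be written as
\[
\bR\pi^-_*L^{-k} \longrightarrow \bR\pi^+_*L^{-k} \longrightarrow C^+_k \longrightarrow \bR\pi^-_*L^{-k}[1] .
\]
Apply $\bD$. By \eqref{GD} and \eqref{KV}, we obtain an exact triangle
\[
\bD(C^+_k) \longrightarrow \cA_{a+k} \xrightarrow{\ \varphi\ } \bR\pi^-_*L^{a+k} \longrightarrow \bD(C^+_k)[1] .
\]
The map $\cH^0(\varphi)$ is an endomorphism of the reflexive sheaf $\cA_{a+k}$. It is invertible outside the support of $C^+_k$, which has codimension at least two, and hence it is invertible. So the cone of $\varphi$ is $C^-_k$.
\end{proof}

When the fibre product is not too large, the vanishing of these complexes is decided by the top cohomology of the fibres.

\begin{thm}\label{purity}
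Suppose that $\dim E \leq n$, and let $k \geq 0$. Then the following are equivalent:
\begin{enumerate}
\item $R^q\pi^+_*L^{-k} = 0$ for all $q > 0$.
\item $R^q\pi^-_*L^{a+k} = 0$ for all $q > 0$.
\item For every exceptional point $y$, we have
\begin{align*}
H^{d^+(y)}(X^+_y, L^{-k}) &= 0 && \text{if } d^-(y) + d^+(y) \geq c(y) - 1, \\
H^{d^-(y)}(X^-_y, L^{a+k}) &= 0 && \text{if } d^-(y) + d^+(y) = c(y).
\end{align*}
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{yeung}, the complexes $C^+_k$ and $C^-_k$ have the same support. So (1) and (2) are equivalent, and they imply (3) by Lemma \ref{bounds}(2).

Conversely, suppose that this support is not empty, and let $y$ be one of its generic points. It is exceptional. Write $c = c(y)$ and $d^{\pm} = d^{\pm}(y)$, so that $d^- + d^+ \leq c$. The stalks of $C^{\pm}_k$ at $y$ have cohomology of finite length. Hence Lemma \ref{yeung} and \eqref{LD} give
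\[
\cH^q(C^+_k)_y \cong \bigl(\cH^{c-1-q}(C^-_k)_y\bigr)^* .
\]
Choose $q$ for which both sides are nonzero. By Lemma \ref{bounds}(1),
\[
d^+ - 1 \;\leq\; c - 1 - d^- \;\leq\; q \;\leq\; d^+ .
\]
If $q = d^+$, then $d^- + d^+ \geq c-1$ and $(R^{d^+}\pi^+_*L^{-k})_y \neq 0$. If $q = d^+ - 1$, then $d^- + d^+ = c$ and $(R^{d^-}\pi^-_*L^{a+k})_y \neq 0$. In both cases, Lemma \ref{bounds}(2) shows that (3) fails.
\end{proof}

The weights $0 < i < a$ on $X^+$ are reached neither by \eqref{KV} nor by Theorem \ref{purity}. For them we use Proposition \ref{small_vanishing}.

\begin{prop}\label{window}
Under the hypotheses of either part of Theorem \ref{main2}, we have $\bR\pi^{\pm}_*L^i = \cA_i$ for all $-d \leq i \leq a+d$.
\end{prop}

\begin{proof}
For $0 \leq k \leq d$ we have $H^d(\bP^d,\cO(-k)) = 0$. This verifies the first line of Theorem \ref{purity}(3). The second line is vacuous in case (1), and in case (2) it is the same vanishing on the fibres of $\pi^-$. Together with \eqref{KV}, this gives
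\begin{equation}\label{partial}
\bR\pi^-_*L^i = \cA_i \ \text{ for } i \leq a+d, \qquad \bR\pi^+_*L^i = \cA_i \ \text{ for } -d \leq i \leq 0 \text{ and for } i \geq a .
\end{equation}
It remains to treat $\pi^+$ for $0 < i < a$, so we may assume that we are in case (1).

We claim that $\pi^+$ is IH-small. Let $y$ be exceptional, put $e := d^-(y) > 0$, and let $S$ be an irreducible component of $X^-_y$ of dimension $e$, with its reduced structure. Take a projective resolution $\widetilde{S} \to S$. The pullback of $L^{-1}$ to $\widetilde{S}$ is nef and big. By Kawamata-Viehweg vanishing, $h^0(\widetilde{S}, \omega_{\widetilde{S}} \otimes L^{-j})$ agrees for $j \geq 1$ with a polynomial in $j$ of degree $e$. So it is nonzero for some $1 \leq j \leq e+1$. Since the direct image of $\omega_{\widetilde{S}}$ embeds in the dualizing sheaf of $S$, we get $H^e(S,L^j) \neq 0$. This group is a quotient of $H^e(X^-_y,L^j)$, so that $R^e\pi^-_*L^j \neq 0$ by Lemma \ref{bounds}(2). By \eqref{partial}, we must have $j > a+d$, and hence $e \geq a+d$. Therefore $2d \leq d + e < c(y)$, which proves the claim.

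Now let $0 < i < a$. By \eqref{KV}, neither $L^i$ nor $L^{-i} \otimes \omega_{X^-} \cong L^{a-i}$ has higher direct images under $\pi^-$. So $\cA_i$ is maximal Cohen-Macaulay by Lemma \ref{bounds}(3). Since $\cA_i = \pi^+_*L^i$, Proposition \ref{small_vanishing} gives $\bR\pi^+_*L^i = \cA_i$.
\end{proof}

\section{Derived categories under flips and flops}

\begin{proof}[Proof of Theorem \ref{main2}]
Put $T^{\pm} := \bigoplus_{i=0}^d \cO(iD^{\pm})$. By Proposition \ref{window}, the bundles $\cEnd(T^{\pm})$ have no higher direct images. Their direct images are the same sheaf of algebras
\[
\Lambda = \bigoplus_{0 \leq i,j \leq d} \cA_{j-i} .
\]
So \eqref{adjoint} gives fully faithful functors $G^{\pm} : \Dperf(Y,\Lambda) \to \Dperf(X^{\pm})$.

Recall from \cite[Lemma 3.2.2]{VdB04a} that, for a projective morphism to an affine Noetherian scheme with fibres of dimension at most $d$, any $d+1$ consecutive powers of an ample and globally generated line bundle generate the derived category of quasi-coherent sheaves. Hence $T^+$ is tilting over $Y$, the functor $G^+$ is an equivalence, and $G^- \circ (G^+)^{-1}$ is the functor required in (1). In case (2), the same lemma shows that $T^-$ is tilting over $Y$ as well. So both $X^-$ and $X^+$ are derived equivalent to $\Lambda$, at the level of $\Dperf$ and of $\Db$.
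\end{proof}

\begin{rem}
In \cite[Section 6]{Yeu19}, Yeung asks whether the localization from perfect complexes of graded $\cA$-modules to perfect complexes on one side of a flop has a fully faithful section. For affine $Y$, the above proof gives such a section over $X^+$ in the situation of Theorem \ref{main2}. Its image is the thick subcategory generated by $\cA, \cA(1), \ldots, \cA(d)$.
\end{rem}

\begin{exmp}\label{cones}
Let $Z$ be a Fano variety of positive dimension with rational Gorenstein singularities, and suppose that $\omega_Z \cong B^{-r}$ for an ample line bundle $B$. Fix $1 \leq d < r$, and let
\[
A := \Bigl(\bigoplus_{m \geq 0} H^0(Z,B^m)\Bigr)[x_0,\ldots,x_d],
\]
where $H^0(Z,B^m)$ has weight $-m$ and each $x_i$ has weight $1$. Then $X^- = \Proj A_{\leq 0}$ is the total space of $(B^{-1})^{\oplus (d+1)}$ over $Z$, and $X^+ = \Proj A_{\geq 0}$ is a bundle over $\bP^d$ whose fibre is the affine cone over $Z$. The conditions \eqref{setting} hold with $a = r-d-1$. The morphism $\pi^+$ has linear fibres of dimension $d$, and $\dim E = \dim Z + d = n-1$. Thus every such cone occurs as a factor of $\Spec A$ in the situation of Theorem \ref{main2}(1).

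If $Z$ is smooth and $r = d+1$, then this is a flop of a smooth variety, and $X^+$ is singular unless the cone is an affine space. In the singular case $X^-$ and $X^+$ are not derived equivalent over $Y$. So the hypothesis on $\pi^-$ cannot be dropped from Theorem \ref{main2}(2).
\end{exmp}

\section{A semismall example}\label{example_sec}

We show that Proposition \ref{small_vanishing} does not extend to morphisms with $2d_X(y) \leq c(y)$, even for line bundles on a crepant resolution that contracts no divisor.

\begin{prop}
There is a small resolution $\pi : X \to Y$ of an affine Gorenstein toric fourfold, and a line bundle $L$ on $X$, such that $\pi_*L$ is maximal Cohen-Macaulay and $R^2\pi_*L \neq 0$.
\end{prop}

\begin{proof}
Let $(\bC^*)^2$ act on $\bC^6$ with coordinates and weights
\[
\begin{array}{cccccc}
x_0 & x_1 & x_2 & z_0 & z_1 & z_2 \\ \hline
1 & 1 & 1 & 0 & -1 & -2 \\
0 & -1 & -2 & 1 & 1 & 1
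\end{array}
\]
Let $Y$ be the affine quotient, and $X$ the GIT quotient for the character $(1,1)$. The ray generators of the fan $\Sigma$ of $X$ are, in the same order,
\[
(0,1,1,0),\ (1,0,1,0),\ (0,0,0,1),\ (0,-1,0,1),\ (1,1,0,1),\ (0,0,1,0).
\]
They are the vertices of two triangles lying in parallel planes of the hyperplane where the last two coordinates add up to $1$. So $Y$ is Gorenstein, all six rays are extremal, and $\pi$ is small.

The semistable locus is the union of the five open sets $x_iz_j \neq 0$ with $i = 0$ or $j = 0$. In each case the two weights form a basis of $\bZ^2$, so $X$ is smooth. Regard $\Sigma$ as a simplicial complex. It is a triangulated ball whose minimal non-faces are
\[
\{x_0,x_1,x_2\}, \qquad \{z_0,z_1,z_2\}, \qquad \{x_0,z_0\}.
\]
Its interior faces are those containing $\{x_1,x_2\}$ or $\{z_1,z_2\}$. Hence the fibre over the torus fixed point $y \in Y$ is the union of the two planes $x_1 = x_2 = 0$ and $z_1 = z_2 = 0$.

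Let $L$ be the line bundle of degree $(-3,3)$. Recall (see \cite[Chapter 9]{CLS11}) that each Laurent monomial $x^uz^v$ of this degree contributes $\widetilde{H}^{q-1}(\Sigma_I)$ to $H^q(X,L)$, where $I$ is the set of variables with negative exponent, and $\Sigma_I$ is the full subcomplex on $I$. The conditions on the exponents are
\[
u_0+u_1+u_2-v_1-2v_2 = -3, \qquad v_0+v_1+v_2-u_1-2u_2 = 3 .
\]
If there is a contribution with $q > 0$, then $I$ is a nonempty proper subset which is a union of minimal non-faces, because otherwise $\Sigma_I$ is empty, a ball or a cone. There are three cases.
\begin{itemize}
\item Suppose that $I = \{x_0,z_0\}$. The sum of the two equations is $u_0+v_0-u_2-v_2 = 0$, which is impossible.
\item Suppose that $I$ contains $z_0,z_1,z_2$, and neither $x_1$ nor $x_2$. Then the second equation is impossible.
\item Suppose that $I$ contains $x_0,x_1,x_2$, and neither $z_1$ nor $z_2$. The first equation forces $u = (-1,-1,-1)$ and $v_1 = v_2 = 0$. The second then gives $v_0 = 0$. Here $\Sigma_I$ is the boundary of a triangle.
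\end{itemize}
So the only higher cohomology of $L$ is $H^2(X,L) = \bC$, spanned by the class of $(x_0x_1x_2)^{-1}$. It is supported at $y$. Exchanging $x$ and $z$, we see that the same holds for $L^{-1}$.

By Lemma \ref{bounds}(3), the sheaf $\pi_*L$ is maximal Cohen-Macaulay away from $y$. By \eqref{GD} and \eqref{LD}, the only nonzero group $H^q_y(\bR\pi_*L)$ with $q < 4$ is $H^2_y(\bR\pi_*L) = \bC$. The fan of $X \setminus X_y$ does not contain the edge $\{x_1,x_2\}$, so its full subcomplex on $\{x_0,x_1,x_2\}$ is contractible. Therefore the generator of $H^2(X,L)$ restricts to zero on $X \setminus X_y$. It follows that the map $H^2_y(\bR\pi_*L) \to H^2(X,L)$ is surjective, and hence bijective. The local cohomology sequence of the exact triangle
\[
\pi_*L \longrightarrow \bR\pi_*L \longrightarrow R^2\pi_*L[-2] \longrightarrow \pi_*L[1]
\]
now gives $H^q_y(\pi_*L) = 0$ for $q < 4$, as required.
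\end{proof}

\end{document}
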